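\documentclass[12pt]{amsart}
\usepackage{amssymb,times}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\OP}{\mathbb{O}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}[1]{\langle #1\rangle}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{Circle actions with three fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the circle acts smoothly with exactly three fixed points on a closed
oriented manifold of positive dimension, we prove that this dimension is
$4$, $8$ or $16$. Moreover, the fixed point data are those of a linear action
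on the complex, quaternionic or Cayley projective plane. This is used to
classify torus actions with three fixed points up to equivariant bordism,
modulo actions without fixed points.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Conner and Floyd \cite{CF} and of Atiyah and Bott \cite{AB},
a central question on transformation groups has been which
representations can occur together at the fixed points of an action on a
closed manifold. For circle actions on oriented manifolds of positive
dimension, a single fixed point is impossible. Two fixed points occur in every
even dimension, and the representations are then those of a rotation of a
sphere.

Three fixed points occur for linear actions on $\CP^2$, $\HP^2$ and $\OP^2$.
These planes also carry Morse functions with three critical points, and by a
theorem of Eells and Kuiper \cite{EK} an oriented manifold with such a function
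has dimension $4$, $8$ or $16$. The corresponding question for circle actions
has been studied in \cite{J3,W}. It does not reduce to the Hopf invariant one
theorem, because the number of fixed points gives no upper bound for the
cohomology of the manifold.

Several partial answers are known. Sinha \cite{S} treated stably complex
$4$-manifolds by means of equivariant bordism. Jang proved that an almost
complex example has dimension $4$ \cite{J1}, and he determined the fixed point
data of oriented $4$-manifolds \cite{J2}. Assuming that all isotropy
submanifolds are orientable, he also determined the data in dimension $8$ and
excluded dimension $12$ \cite{J3}. Wiemeler \cite{W} showed that the dimension
always has the form $4\cdot 2^a$ or $8\cdot(2^a+2^b)$ with $a\neq b$, and he
obtained further restrictions for spin and for unitary manifolds. This leaves
infinitely many dimensions. To our knowledge, no upper bound for the dimension
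of an oriented example was known. The nonequivariant theory suggests none:
closed smooth manifolds with the rational cohomology of a projective plane
exist in dimensions $32$, $128$ and $256$ \cite{Su,KS}.

In Theorem \ref{main} we settle the question. The dimension is $4$, $8$ or $16$,
and the oriented representations at the fixed points are those of a linear
action. We make no assumption on spin structures, on cohomology or on the
isotropy submanifolds.

Our approach loosely resembles Hanke's description \cite{H} of geometric unitary
bordism for tori as a pull back. There, fixed point data are realizable
exactly if they pass two separate tests. They have to satisfy the integrality
conditions of tom Dieck \cite{tD}, and they have to lie in the geometric cone,
that is, to come from actual normal bundles instead of virtual ones. Hanke's theorem
concerns unitary manifolds, and we do not apply it. The resemblance is that we also
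work with fixed point data and compare integrality conditions with a geometric
condition.

In dimension $4m$, integrality forces the differences $\chi_f,\chi_g,\chi_h$ of
the three tangential characters to vanish to order $m$ at the identity. The
geometric condition provides isotropy submanifolds which join the fixed
points. If $m>2$, the submanifolds belonging to the three largest weights
$w_1>w_2>w_3$ form a triangle, and going around it gives an identity
\begin{multline*}
 \coth(w_1s)\,\chi_f+\coth(w_2s)\,\chi_g+\coth(w_3s)\,\chi_h\\
 =16\mu\,\sinh\big((w_1-w_2)s\big)\sinh\big((w_2-w_3)s\big)
 \sinh\big((w_1-w_3)s\big)
\end{multline*}
with a positive integer $\mu$. The left hand side vanishes to order at least
$m-1$ at $s=0$, and the right hand side to order exactly $3$. Hence $m\le4$.
The same identity leads to the weights of the Cayley plane.

Localization formulas and congruences modulo a large weight are standard tools
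in this subject, see \cite{AB,Ko,J3}. The new ingredient is the reflection
formula in Proposition \ref{reflection}, which combines congruences for
different weights. Proposition \ref{lonely} allows us to use it when
isotropy submanifolds are not orientable.

\section{Review of fixed point data}\label{review}

All manifolds and actions are smooth. Let $S^1$ act on a closed oriented
manifold $M$ of dimension $2n>0$ with finitely many fixed points $P_i$. We
write $\C_w$ for the representation $z\mapsto z^w$.

\begin{defn}
Choose an isomorphism of real representations
\[
  T_{P_i}M\cong\bigoplus_{w\geq1}\C_w^{\,V_i(w)} .
\]
The function $V_i$ is the multiset of {\em weights} at $P_i$. The {\em sign}
$\eps_i$ is $+1$ if the complex orientation agrees with that of $M$, and $-1$
otherwise. The pairs $(V_i,\eps_i)$ are the {\em fixed point data} of $M$.
\end{defn}

A {\em virtual multiset} is an integer valued function $V$ of finite support on
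the positive reals. We put
\[
  e(V)=\prod_w w^{V(w)},\qquad
  F(V)=\prod_w\Big(\frac{1+t^w}{1-t^w}\Big)^{V(w)} .
\]
We need the following two consequences of the localization theorem.

\begin{prop}[\cite{AS}, Sections 6 and 8; \cite{AH}]\label{local}
\begin{itemize}
\item[(a)] Let $Q$ be a symmetric polynomial in $x_1^2,\ldots,x_n^2$, where
$\deg x_j=1$, and let $Q(V_i)$ be its value on the weights at $P_i$. The sum
\[
  \sum_i \eps_i\,\frac{Q(V_i)}{e(V_i)}
\]
is zero if $\deg Q<n$. It is the Pontrjagin number of $M$ associated with $Q$
if $Q$ is homogeneous of degree $n$.
\item[(b)] $\sum_i\eps_iF(V_i)=\sum_i\eps_i=\sign(M)$, identically in $t$.
\end{itemize}
\end{prop}

From now on there are exactly three fixed points $P_1,P_2,P_3$. The next two
lemmas collect elementary consequences of Proposition \ref{local}. Arguments of
this kind are familiar from \cite{J2,J3,W}, and we include them for completeness.

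\begin{lem}\label{basic}
\begin{itemize}
\item[(a)] We have $n=2m$ and $\sign(M)=\pm1$. One of the numbers $1/e(V_i)$ is
the sum of the other two, and the weights determine the signs up to a
simultaneous change.
\item[(b)] $V_1(w)+V_2(w)+V_3(w)$ is even for all $w$. If $w$ divides all
weights, then $\sum_i\eps_iV_i(w)=0$.
\item[(c)] If $\deg Q<m$, then $Q(V_1)=Q(V_2)=Q(V_3)$.
\end{itemize}
\end{lem}

\begin{proof}
The signature is odd, so $n$ is even. The rest of (a) follows from
$\sum_i\eps_i/e(V_i)=0$. Reducing Proposition \ref{local}(b) modulo $4$ gives
\[
  \sum_w\big(V_1(w)+V_2(w)+V_3(w)\big)\frac{t^w}{1-t^w}\equiv0\pmod2 ,
\]
so there is no smallest $w$ with an odd coefficient. If $w$ divides all weights,
the coefficient of $t^w$ in $\sum_i\eps_iF(V_i)$ is $2\sum_i\eps_iV_i(w)$. This
proves (b). For (c), apply Proposition \ref{local}(a) to
$(Q-Q(V_2))(Q-Q(V_3))$. It shows that $Q(V_1)$ equals one of the other two
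values. The same holds for $Q(V_2)$ and $Q(V_3)$, so all three agree.
\end{proof}

\begin{lem}\label{distinct}
If $m>1$, then $m$ is even and $V_1,V_2,V_3$ are pairwise distinct.
\end{lem}

\begin{proof}
Let $m>1$ be odd. A decomposable monomial in the Pontrjagin classes of top
degree has a factor $p_j$ with $2j<m$. By Lemma \ref{basic}(c) and Proposition
\ref{local}(a), its characteristic number vanishes. The signature theorem
\cite{Hi} now reads
\[
  \sign(M)=\frac{2^{2m}(2^{2m-1}-1)\,|B_{2m}|}{(2m)!}\;p_m[M] .
\]
The $2$-adic valuation of the coefficient is one less than the number of ones
in the binary expansion of $m$. It is therefore positive, which contradicts
$\sign(M)=\pm1$.

Let $m$ be even and suppose $V_1=V_2$. Lemma \ref{basic}(a) gives
$\eps_1=\eps_2=-\eps_3$, hence $2F(V_1)=1+F(V_3)$. By Lemma \ref{basic}(b) we have
$V_3=2A$ for a multiset $A$ with $m$ elements. On the unit circle each factor
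of $F(A)$ is imaginary, so $F(A)$ is real. Thus $F(V_1)\geq1/2$ on the unit
circle, away from its poles. But $F(V_1)$ vanishes at $t=e^{i\pi/w}$, where $w$
is the largest weight at $P_1$.
\end{proof}

We recall the linear actions. Let $P$ be $\CP^2$, $\HP^2$ or $\OP^2$, and let
$T_P$ be a maximal torus of $PU(3)$, $PSp(3)$ or $F_4$, respectively. An action
of a torus $T$ on $P$ is {\em linear} if it is given by a homomorphism
$T\to T_P$. The torus $T_P$ has three fixed points. In suitable coordinates
$k_j$ on its Lie algebra, the weights of a linear circle action at these
points are
\begin{equation}\label{triangle}
  V_1=B+C,\qquad V_2=A+C,\qquad V_3=A+B ,
\end{equation}
where $A,B,C$ consist of the absolute values of the following numbers.
\[
\begin{array}{c|ccc}
 & A & B & C\\ \hline
\CP^2 & k_2-k_3 & k_1-k_3 & k_1-k_2\\
\HP^2 & k_2\pm k_3 & k_1\pm k_3 & k_1\pm k_2\\
\OP^2 & \ k_2\pm k_3,\ k_1\pm k_4\ &\ k_1\pm k_3,\ k_2\pm k_4\ &\ k_1\pm k_2,\ k_3\pm k_4
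\end{array}
\]
In the last row, $A,B,C$ come from the three $8$-dimensional representations of
$Spin(8)\subset F_4$, see \cite{Ad}. In each row the listed linear forms generate
the character lattice of $T_P$. Hence any $k_j$ for which all entries are
nonzero integers define a linear circle action with three fixed points.

\section{Geometric realizability}

\begin{thm}\label{main}
Let $S^1$ act with exactly three fixed points on a closed oriented manifold $M$
of positive dimension. Then $\dim M\in\{4,8,16\}$. The fixed point data of $M$
are those of a linear action on $\CP^2$, $\HP^2$ or $\OP^2$, with one of its two
orientations.
\end{thm}

Before proving this we draw two consequences.

\begin{cor}\label{torus}
Let a torus $T$ act with exactly three fixed points on a closed oriented
manifold $M$ of positive dimension. Then there is a linear $T$-action on a
suitably oriented plane $P\in\{\CP^2,\HP^2,\OP^2\}$ with the same oriented
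representations at the fixed points. The $T$-manifold $M$ is equivariantly
oriented bordant to the disjoint union of $P$ and a $T$-manifold without fixed
points. In particular, $M$ has the Pontrjagin numbers of $P$.
\end{cor}

\begin{proof}
Outside finitely many proper subspaces, an integral vector $\xi$ in the Lie
algebra of $T$ generates a circle with the same fixed points as $T$. By Theorem
\ref{main}, the weights of $T$ evaluated on $\xi$ can be matched, up to sign, with the
entries of the table for some values $k_j$. There are finitely many choices of
a matching and of signs. For each choice, the vectors $\xi$ for which suitable
$k_j$ exist form a linear subspace. A lattice is not contained in a finite union
of proper subspaces, so one choice works for all $\xi$. Since the entries of
the table generate the character lattice of $T_P$, this choice defines a
homomorphism $T\to T_P$ with the required weights. Lemma \ref{basic}(a), applied
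to one generic circle, shows that the orientations agree for one orientation
of $P$.

Now attach three equivariant $1$-handles to $(M\sqcup-P)\times[0,1]$ at
corresponding fixed points. The new boundary has no fixed points. The last
assertion follows from Proposition \ref{local}(a).
\end{proof}

The number of isolated fixed points equals the Euler characteristic. This gives
the following statement, which applies to the rational projective planes of
\cite{Su,KS}.

\begin{cor}
A closed orientable manifold of Euler characteristic $3$ and of dimension
different from $0,4,8,16$ admits no circle action with finite fixed point set.
\end{cor}

The proof of Theorem \ref{main} has three steps. Proposition \ref{lonely}
provides congruences between the $V_i$. Proposition \ref{reflection} turns each
congruence modulo a large weight into an identity of functions, and Proposition
\ref{dimension} combines three of these identities to bound the dimension. The
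weights are then determined in Section \ref{weights}.

For $d\geq1$ let $Y_i(d)$ be the component of $M^{\Z/d}$ containing $P_i$. Its
dimension is $2N_i(d)$, where
\[
  N_i(d)=\sum_{d\,\mid\, w}V_i(w) .
\]
If $Y_i(d)$ is orientable, the next statement is the classical theorem
excluding a single fixed point. For even $d$ it need not be orientable.

\begin{prop}\label{lonely}
If $N_i(d)>0$, then $Y_i(d)$ contains a fixed point different from $P_i$.
\end{prop}

\begin{proof}
Suppose that it does not. Replace $d$ by the largest weight at $P_i$ which is
divisible by $d$. This can only shrink $Y=Y_i(d)$. Now the circle
$S=S^1/(\Z/d)$ acts on $Y$ with the single fixed point $P_i$, and all its weights
there are $1$. Let $\dim Y=2l$. The fixed set of the involution in $S$ is
$\{P_i\}\sqcup Z$, where $Z$ is a closed invariant submanifold without
$S$-fixed points. Let $D$ be an invariant disc around $P_i$, and let $U$ be a
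closed invariant tubular neighbourhood of $Z$ in $Y$ disjoint from $D$.

We claim that $U$ is orientable. Let $\nu$ be the normal bundle of $Y$ in $M$. A
generator $\gamma$ of $\Z/2d\subset S^1$ fixes $Z$ and acts on the fibres of
$\nu|_Z$. Its square generates $\Z/d$, so it fixes no nonzero vector of $\nu$.
Hence $\gamma$ has no real eigenvalue on $\nu|_Z$, and this bundle has a complex
structure. Since $M$ is oriented, $TY|_Z$ is orientable. This proves the claim.

Let $Y_0$ be the closure of $Y\setminus(U\cup D)$. All isotropy groups on $Y_0$
are finite of odd order. Therefore $Y_0/S$ is a compact orbifold whose local
groups have odd order. It is a homology manifold over $\Z_{(2)}$ and over $\Z/2$,
with boundary
\[
  \partial U/S\ \sqcup\ \CP^{l-1} ,
\]
and its cohomology with these coefficients is the Borel cohomology of $Y_0$. Let
$c\in H^2(Y_0/S;\Z_{(2)})$ be the image of a generator of $H^2(BS;\Z)$. Modulo $2$,
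the class $c^{l-1}$ evaluates to zero on the whole boundary and to $1$ on
$\CP^{l-1}$.

On the oriented orbifold $\partial U/S$ the value of $c^{l-1}$ is an element of
$\Z_{(2)}$. This element is zero. Indeed, $S$ has no fixed points in $U$, so
$\partial U/S$ bounds the oriented orbifold $U/S$, over which $c$ extends as a
rational class. Reducing modulo $2$ we obtain a contradiction.
\end{proof}

Let $W$ be the largest weight of $M$. A weight $w$ is called {\em large} if
$w>W/2$. We put
\[
  f=V_1-V_2,\qquad g=V_3-V_1,\qquad h=V_2-V_3 ,
\]
so that $f+g+h=0$.

\begin{defn}
Let $\varphi$ be a virtual multiset supported on $\{1,\ldots,W\}$, extended to an
even function on $\Z$ with $\varphi(0)=0$. A positive integer $w$ is a {\em period}
of $\varphi$ if $\sum_{j\in\Z}\varphi(x+jw)=0$ for all $x\in\Z$.
\end{defn}

For $w>W/2$ this means that $\varphi(w)=0$ and
\begin{equation}\label{period}
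  \varphi(x)+\varphi(w-x)+\varphi(w+x)+\varphi(2w-x)=0\qquad(0<x<w) .
\end{equation}
If $P_j\in Y_i(w)$, the tangent spaces at $P_i$ and $P_j$ are isomorphic
representations of $\Z/w$. Hence $w$ is a period of $V_i-V_j$.

\begin{lem}\label{types}
A large weight $w$ occurs at exactly two fixed points $P_i,P_j$. It has the same
multiplicity at both, and it is a period of $V_i-V_j$.
\end{lem}

\begin{proof}
If $w$ occurred at all three points, then every $F(V_i)$ would vanish at
$t=e^{i\pi/w}$, because no weight is divisible by $2w$. This contradicts
$\sign(M)\neq0$. As $V_i(w)=N_i(w)$, the rest follows from Proposition
\ref{lonely}.
\end{proof}

We say that a large weight has {\em type} $f$, $g$ or $h$ according to which of
these is $\pm(V_i-V_j)$. If its multiplicity is $\mu$, the value of $(f,g,h)$ at
this weight is
\begin{equation}\label{values}
  (0,-\mu,\mu),\qquad(\mu,0,-\mu),\qquad(-\mu,\mu,0)
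\end{equation}
for the types $f$, $g$, $h$, respectively.

We use a variable $s$ and the abbreviations $[x]=2\sinh(xs)$ and
$\ch{x}=2\cosh(xs)$. They satisfy
\[
  [x][y]=\ch{x+y}-\ch{x-y},\qquad [x]\ch{y}=[x+y]+[x-y] .
\]
For a virtual multiset $\varphi$ put
\begin{gather*}
  \chi_\varphi=\sum_{x>0}\varphi(x)\ch{2x},\qquad
  \sigma_\varphi=\sum_{x>0}\varphi(x)[2x],\\
  E_w(\varphi)=\sum_{x>w}\varphi(x)[2x-2w] .
\end{gather*}
The function $\chi_\varphi$ is the character of $\varphi$, and it determines
$\varphi$. The Taylor coefficients of $\chi_{V_i}$ are multiples of the even power
sums of the weights. Thus Lemma \ref{basic}(c) gives
\begin{equation}\label{order}
  \chi_f,\ \chi_g,\ \chi_h=O(s^m) .
\end{equation}

\begin{prop}\label{reflection}
If $w>W/2$ is a period of $\varphi$, then
\begin{equation}\label{one}
  \coth(ws)\,\chi_\varphi=\sigma_\varphi+2E_w(\varphi) .
\end{equation}
If $w>w'>W/2$ are two periods of $\varphi$, then
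\begin{equation}\label{two}
  \frac{[w-w']}{[w][w']}\,\chi_\varphi=E_{w'}(\varphi)-E_w(\varphi) .
\end{equation}
\end{prop}

\begin{proof}
Write $\delta_x$ for the multiset $\{x\}$. By \eqref{period}, $\varphi$ is a linear
combination of the elements $\delta_x-\delta_{x-w}$ with $w<x\le W$ and
$\delta_x-\delta_{w-x}$ with $w/2<x<w$. Both have character $[w][2x-w]$. For the
first, $\sigma=[w]\ch{2x-w}$ and $E_w=[2x-2w]$. For the second,
$\sigma=\ch{w}[2x-w]$ and $E_w=0$. Since
\[
  \ch{w}[2x-w]-[w]\ch{2x-w}=2[2x-2w] ,
\]
formula \eqref{one} holds in both cases. Subtracting two instances of \eqref{one}
gives \eqref{two}.
\end{proof}

The term $\sigma_\varphi$ is linear in $\varphi$ and does not depend on $w$. It will
cancel in the sum over $f,g,h$, although the three periods are different.

\begin{prop}\label{dimension}
Suppose that $m>2$. Then $m=4$, and there are at least three distinct large
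weights. Let $w_1>w_2>w_3$ be the three largest, and put $a=w_1-w_2$ and
$b=w_2-w_3$. For a suitable numbering of the fixed points, $w_1,w_2,w_3$ have types $f,g,h$,
the weights $w_1$ and $w_2$ have the same multiplicity $\mu$, and
\begin{equation}\label{key}
  \coth(w_1s)\,\chi_f+\coth(w_2s)\,\chi_g+\coth(w_3s)\,\chi_h=2\mu\,[a][b][a+b] .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{distinct} we have $m\geq4$, and $f,g,h$ are nonzero. Number the
fixed points so that $w_1=W$ has type $f$. Then $f(w_1)=0$ and $f(x)=-f(w_1-x)$ for
$0<x<w_1$, hence
\begin{equation}\label{top}
  \chi_f=[w_1]\sum_{x>w_1/2}f(x)\,[2x-w_1] .
\end{equation}
By \eqref{order} the sum has at least two nonzero terms. So $w_2$ and $w_3$
exist. Let $\mu_j$ be the multiplicity of $w_j$.

If $w_2$ had type $f$, then \eqref{two} would give $\chi_f=0$. After
interchanging $P_1$ and $P_2$ if necessary, $w_2$ therefore has type $g$.

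If $w_3$ had type $f$ or $g$, then \eqref{two} and \eqref{values} would give,
respectively,
\[
  \frac{[a+b]}{[w_1][w_3]}\,\chi_f=\mu_2[2b] ,\qquad
  \frac{[b]}{[w_2][w_3]}\,\chi_g=\mu_1\big([2a]-[2a+2b]\big) .
\]
In either equation the left hand side is $O(s^3)$, while the right hand side
has a nonzero linear term. So $w_3$ has type $h$.

Now add the equations \eqref{one} for $(f,w_1)$, $(g,w_2)$ and $(h,w_3)$. We have
$\sigma_f+\sigma_g+\sigma_h=0$ and
\[
  E_{w_1}(f)=0,\qquad E_{w_2}(g)=-\mu_1[2a],\qquad
  E_{w_3}(h)=\mu_1[2a+2b]-\mu_2[2b] .
\]
Hence the left hand side of \eqref{key} equals
$2(\mu_1[2a+2b]-\mu_1[2a]-\mu_2[2b])$. It is $O(s^{m-1})$ by \eqref{order}. The
vanishing of the linear term gives $\mu_1=\mu_2$. Now \eqref{key} follows from
\[
  [2a+2b]-[2a]-[2b]=[a][b][a+b] .
\]
This function vanishes to order exactly $3$, so $m-1\le3$.
\end{proof}

Thus $m\in\{1,2,4\}$, which is the first assertion of Theorem \ref{main}.

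\section{The weights}\label{weights}

By Lemma \ref{basic}(a), it remains to show that $V_1,V_2,V_3$ are the weights of
a linear action. We begin with the Cayley plane.

\begin{prop}\label{cayley}
If $m=4$, the weights are those of a linear action on $\OP^2$.
\end{prop}

\begin{proof}
We keep the notation of Proposition \ref{dimension} and its proof. Define
$k_1>k_2>k_3>0$ by
\[
  w_1=k_1+k_2,\qquad w_2=k_1+k_3,\qquad w_3=k_2+k_3 ,
\]
so that $a=k_2-k_3$ and $b=k_1-k_2$. Put $K_j=\ch{2k_j}$ and $L_j=[2k_j]$. Then
\[
  K_1-K_2=[w_1][b],\qquad K_1-K_3=[w_2][a+b],\qquad K_2-K_3=[w_3][a] .
\]
We regard \eqref{key} and $\chi_f+\chi_g+\chi_h=0$ as two independent linear
equations for three meromorphic functions. Their general solution is
\begin{equation}\label{general}
\begin{split}
  \chi_f&=(K_1-K_2)(\mu K_3-\Sigma),\\
  \chi_g&=(K_3-K_1)(\mu K_2-\Sigma),\\
  \chi_h&=(K_2-K_3)(\mu K_1-\Sigma),
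\end{split}
\end{equation}
with an arbitrary meromorphic function $\Sigma$. To check \eqref{key}, use the
identities
\[
  \coth((k_i+k_j)s)\,(K_i-K_j)=L_i-L_j,\qquad L_iK_j-L_jK_i=2[2k_i-2k_j] .
\]
In our case $\Sigma$ is even, and $\Sigma(0)=2\mu$ by \eqref{order}. We claim that
\begin{equation}\label{claim}
  \Sigma=\mu\ch{2k_4}\quad\text{for some }k_4\in\tfrac12\Z .
\end{equation}
Let $w_4$ be the largest large weight below $w_3$, if there is one.

\smallskip
{\em Case 1: $w_4$ has type $h$.} Formula \eqref{two} for the periods $w_3,w_4$ of
$h$ has the right hand side
\begin{multline*}
  \mu\big([2w_1-2w_4]-[2w_2-2w_4]-[2w_1-2w_3]+[2w_2-2w_3]\big)\\
  =\mu\,[a]\,[w_3-w_4]\,[2k_1-w_4] .
\end{multline*}
Hence $\chi_h=\mu[w_3][a][w_4][2k_1-w_4]$. Comparing with \eqref{general} gives
\eqref{claim} with $k_4=w_4-k_1$.

\smallskip
{\em Case 2: $w_4$ has type $f$ or $g$.} Apply \eqref{two} to the periods $w_1,w_4$
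of $f$ or to the periods $w_2,w_4$ of $g$. The linear term of the right hand side
has to vanish, and in both cases this says
\begin{equation}\label{linear}
  \mu(w_2-w_4)=\mu_3(w_3-w_4) .
\end{equation}
In particular $\mu_3>\mu$. For an integer $x$ with $0<x\le w_3-w_4$, add the
equations \eqref{period} for $(f,w_1)$, $(g,w_2)$ and $(h,w_3)$. Since
$2w_3-x>w_1$, the result is
\[
  f(w_1-x)+g(w_2+x)+g(w_2-x)+h(w_3+x)+h(w_3-x)=0 .
\]
Suppose also that $x\le b$. By \eqref{values}, the first two terms vanish unless
$x=a$, and then they cancel. The next two vanish unless $x=b$, and then their sum
is $\mu_3-\mu$. Thus $h(w_3-x)=0$ if $x<b$, and $h(w_3-x)=\mu-\mu_3<0$ if $x=b$.

As $h(w_4)\neq0$, we conclude that $w_3-w_4\geq b$. Taking $x=b$ shows that
$w_3-b$ is a large weight of type $g$. So $w_4=w_3-b$, and \eqref{linear} gives
$\mu_3=2\mu$. Formula \eqref{two} becomes
\[
  \frac{[2b]}{[w_2][w_4]}\,\chi_g=\mu\big([2a]-[2a+4b]+2[2b]\big)
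  =-\mu\,[2b]\,[a+b]^2 .
\]
Hence $\mu K_2-\Sigma=\mu[w_4][a+b]$. Since $w_4+a+b=2k_2$, this is \eqref{claim}
with $2k_4=w_4-a-b$.

\smallskip
{\em Case 3: $w_4$ does not exist.} Put $v=2w_3-w_1=2k_3-b>0$. By \eqref{top},
\[
  \chi_f=[w_1]\big(\mu[2k_3+b]-\mu_3[v]\big) .
\]
So $\Sigma=(\mu_3-\mu)[v]/[b]$, and from $\Sigma(0)=2\mu$ we get
\[
  \Sigma=2\mu\,\frac{b\,\sinh(vs)}{v\,\sinh(bs)} .
\]
Choose complex numbers $k_4$ and $\theta$ with
$\Sigma=\mu\ch{2k_4}+\theta s^4+O(s^6)$, and let
$q=\frac13(k_1^2+\cdots+k_4^2)$. Expanding \eqref{general} gives
\begin{align*}
 \chi_f&=4(k_1^2-k_2^2)s^4\big(4\mu(k_3^2-k_4^2)(1+qs^2)-\theta s^2\big)+O(s^8),\\
 \chi_g&=4(k_3^2-k_1^2)s^4\big(4\mu(k_2^2-k_4^2)(1+qs^2)-\theta s^2\big)+O(s^8).
\end{align*}
On the other hand, Proposition \ref{local}(a) for the power sums of degree less
than $8$ gives
\[
  \frac{\eps_2}{e(V_2)}\,\chi_f-\frac{\eps_3}{e(V_3)}\,\chi_g=O(s^8) .
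\]
If $\theta$ were nonzero, these equations would imply $k_2^2=k_3^2$. Hence
$\theta=0$. Comparing the coefficients of $s^2$ and $s^4$ in $\log(\Sigma/2\mu)$, we find
\[
  \frac{v^2-b^2}{6}=\frac{(2k_4)^2}{2},\qquad
  \frac{v^4-b^4}{180}=\frac{(2k_4)^4}{12} .
\]
It follows that $v=b$ or $v=2b$. Then $\Sigma=\mu\ch{0}$ or $\Sigma=\mu\ch{b}$.
This finishes the proof of \eqref{claim}.

\smallskip
Put $K_4=\ch{2k_4}$. Since $f,g,h$ are nonzero, $K_1,\ldots,K_4$ are pairwise
distinct. Let $V_i'$ be the multisets \eqref{triangle} given by $k_1,\ldots,k_4$
and the last row of the table. After doubling, these are the weights of a
linear action on $\OP^2$ with three fixed points. So they satisfy Proposition
\ref{local} for suitable signs $\eps_i'$. We have
\[
  \chi_A=K_2K_3+K_1K_4,\quad\chi_B=K_1K_3+K_2K_4,\quad\chi_C=K_1K_2+K_3K_4 .
\]
Thus \eqref{general} and \eqref{claim} say that $V_i-V_j=\mu(V_i'-V_j')$, that is,
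\[
  V_i=\mu V_i'+\Omega
\]
for a virtual multiset $\Omega$ independent of $i$.

By Lemma \ref{basic}(a), the largest of the numbers $1/e(V_i')$ is the sum of the
other two, and the same holds for their $\mu$-th powers. This forces $\mu=1$,
and the signs $\eps_i$ and $\eps_i'$ agree up to a simultaneous change. Now
$F(V_i)=F(\Omega)F(V_i')$, so Proposition \ref{local}(b) shows that $F(\Omega)$ is
constant. Its expansion at $t=0$ gives $\Omega=0$. Hence $V_i=V_i'$. In
particular, all entries of the table are integers.
\end{proof}

In the two remaining dimensions we first establish \eqref{triangle}. Call a
weight $w$ {\em unbalanced} if one of the numbers $V_i(w)$ exceeds the sum of the
other two. If no weight is unbalanced, then by Lemma \ref{basic}(b) there are
multisets $A,B,C$, each with $m$ elements, for which \eqref{triangle} holds.

\begin{lem}\label{balanced}
If $m\le2$, no weight is unbalanced.
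\end{lem}

\begin{proof}
By Proposition \ref{lonely} for $d=1$, all fixed points lie in one component of
$M$. Passing to this component and to a quotient of $S^1$, we may assume that
the weights have no common divisor. Let $w$ be an unbalanced weight, and let $Y=Y_i(w)$ for a point $P_i$ at
which it occurs.

Suppose that $Y$ contains only two fixed points $P_i,P_j$. Proposition \ref{lonely}
then gives $N_i(d)=N_j(d)$ for all multiples $d$ of $w$. Hence $V_i(w)=V_j(w)$, and $w$
is balanced. So $Y$ contains all three fixed points. If $Y$ were orientable,
Lemma \ref{basic}(b) applied to $Y$ would again show that $w$ is balanced.

Thus $Y$ is not orientable. Its normal bundle must have a nonzero summand on
which a generator of $\Z/w$ acts by $-1$. So $w$ is even and $N_i(w/2)>N_i(w)>0$.
These two numbers are independent of $i$, hence even by Lemma \ref{basic}(b). This
is impossible for $m=1$. For $m=2$ it gives $N_i(w)=2$ and $N_i(w/2)=4$, so $w=2$.

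All other weights are therefore balanced. After renumbering,
\[
  V_1=\{2,2,y,z\},\qquad V_2=\{2r,2r',x,z\},\qquad V_3=\{2r,2r',x,y\} ,
\]
where $r\geq r'\geq2$ and $x,y,z$ are odd. By Lemma \ref{distinct} we may assume
$y<z$. The equation $\sum_i\eps_i/e(V_i)=0$ reads
\[
  x\,r\,r'=z\pm y .
\]
In particular $z>r$ and $z>2x$, so $z$ is a large weight. By Lemma \ref{types}, the
multisets $\{2,2,y\}$ and $\{2r,2r',x\}$ agree up to signs modulo $z$. Hence one
of $2r,2r'$ is congruent to $\pm2$. Being even and lying in $[4,2z)$, it equals
$2z-2$. So $r=z-1$, and the displayed equation forces $x=1$, $r'=2$ and $y=z-2$.
The congruence now gives $1\equiv\pm2\pmod z$, that is, $z=3$. We are left with
\[
  V_1=\{1,2,2,3\},\qquad V_2=\{1,3,4,4\},\qquad V_3=\{1,1,4,4\}
\]
and $\eps_2=\eps_3=-\eps_1$. These data violate Proposition \ref{local}(a) for the
sum of squares, because $\frac{18}{12}\neq\frac{42}{48}+\frac{34}{16}$.
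\end{proof}

\begin{prop}\label{small}
If $m=1$ or $m=2$, the weights are those of a linear action on $\CP^2$ or
$\HP^2$, respectively.
\end{prop}

\begin{proof}
Write the weights as in \eqref{triangle}, numbered so that
$\eps_1=\eps_2=-\eps_3$. For $m=1$, Lemma \ref{basic}(a) gives $e(A)+e(B)=e(C)$. These
are the weights of $\CP^2$.

Let $m=2$. Proposition \ref{local}(b) is equivalent to
\[
  \frac{F(C)-1}{F(C)+1}=\frac{F(A)-1}{F(A)+1}\cdot\frac{F(B)-1}{F(B)+1} .
\]
Let $a^+>a^-\geq0$ be the sum and the difference of the two elements of $A$, and
define $b^\pm$ and $c^\pm$ likewise. With $t=e^{-2s}$ the equation becomes
\[
  \ch{c^-}\ch{a^+}\ch{b^+}=\ch{c^+}\ch{a^-}\ch{b^-} .
\]
Comparing the zeros closest to the origin and cancelling factors one at a time,
we see that $\{c^-,a^+,b^+\}=\{c^+,a^-,b^-\}$ as multisets. The largest element has to
be $c^+$, and it equals $a^+$ or $b^+$. By symmetry assume $c^+=a^+$. Then $b^+=a^-$
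and $c^-=b^-$. These are the weights of $\HP^2$ for
$(k_1,k_2,k_3)=\frac12(b^-,a^+,a^-)$.
\end{proof}

Propositions \ref{dimension}, \ref{cayley} and \ref{small} together prove Theorem
\ref{main}.

\section{The role of the hypotheses}

Orientability cannot be dropped. Scalar multiplication on $\C^n$ induces an action
on $\RP^{2n}=P(\C^n\oplus\R)$ with one fixed point, and an action on $S^{2n}$ with
two. For $n\geq2$ we may join these manifolds along free orbits. The result is a
closed connected manifold of dimension $2n$ with three fixed points.

The theorem also fails for finite groups. The rotation of order three of the
hexagonal $2$-torus has exactly three fixed points.

Finally, the data have to come from actual representations. In homotopy
theoretic unitary bordism one can multiply the class of a linear $\CP^2$ by the
Euler class of any complex representation without trivial summand. The product
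satisfies all integrality conditions, and its fixed point data still consist of
three terms. However, it lies in a lower degree, and the tangent representations
have all been changed by a common virtual summand. This is the kind of ambiguity
represented by $\Omega$ in the proof of Proposition \ref{cayley}.

We make no claim about the diffeomorphism type of $M$. It is not determined by
the fixed point data, since $M$ can be changed by surgeries along free orbits.

\end{document}
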